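\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Knot Type of a Long Random Polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, to first order, the knot type of a random closed polygon with $n$ edges in $\R^3$. The results hold for equilateral and Gaussian polygons, for the symmetric measure of Cantarella, Deguchi and Shonkwiler, and for every rotationally invariant edge distribution satisfying two moment conditions. We prove that knotting is localized: apart from a summand of expected crossing number $O(n\rho^{-\eps})$, the knot is a connected sum of knots tied in isolated arcs of at most $\rho$ edges. The minimal crossing number has order $n$, although the average crossing number of equilateral and Gaussian polygons has order $n\log n$, and there is no giant prime summand.

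We then prove a law of large numbers for the prime decomposition. Each prime knot $K$ occurs $(\lambda_K+o(1))n$ times, with $0<\lambda_K<\infty$. The genus, bridge number, braid index and simplicial volume are asymptotic to constant multiples of $n$, and the constants are convergent sums over these rates.
\end{abstract}

\maketitle

\section{Introduction}

A closed random walk in $\R^3$ is the basic model of a ring polymer without excluded volume. A ring changes shape constantly but cannot pass through itself, so what persists is its knot type. Frisch, Wasserman and Delbr\"uck conjectured that a long ring is very likely to be knotted. This has been proved on the lattice~\cite{SW,Pip} and for Gaussian and equilateral polygons~\cite{DPS,Diao}. This paper is about the next question: \emph{which} knot is it?

Cantarella, Grosberg, Kusner and Shonkwiler~\cite{CGKS} approached knotting through geometry. They found the expected total curvature of a closed $n$-gon, asymptotically for a broad class of edge distributions and exactly for the symmetric measure of~\cite{CDS}. From the F\'ary--Milnor theorem they deduced that a definite fraction of hexagons and heptagons are unknotted, and they suggested the average crossing number as a further target. For equilateral polygons its expectation is $\frac{3}{16}n\log n+O(n)$~\cite{DDKMS}, and it has the same order for Gaussian polygons~\cite{DE}. The logarithm appears because every length scale contributes about the same number of crossings. Large scales also contribute real topology: Jungreis~\cite{Jun} and Diao, Nardo and Sun~\cite{DNS} showed that a long polygon is very likely to be knotted globally, and not only in small arcs. These results leave open whether the knot itself needs $n\log n$ crossings, and whether most of its complexity lies in one giant prime summand.

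Numerical experiments suggest that prime summands are usually tight~\cite{Kat} and separate from one another along the ring~\cite{Tub}. This picture of \emph{knot localization} is the usual justification for the conjectured asymptotics of knot probabilities~\cite{XTDW}. Recently Cantarella, Deguchi, Schumacher, Shonkwiler and Uehara~\cite{CDSSU} counted prime summands in self-avoiding polygons with up to $2^{27}$ edges. They found that the number of summands of a given type per edge appears to converge, and they asked, following Whittington, how ever larger knots affect this rate. Linear lower bounds on knot complexity are known on the lattice~\cite{SSW}. For the off-lattice models above we know of no earlier proof that a knotting rate exists, and of no upper bound on the crossing number better than $O(n\log n)$.

We establish this picture for polygons without excluded volume. Theorem~\ref{thm:loc} says that the knot is a connected sum of knots tied in arcs of at most $\rho$ edges, together with a remainder of expected crossing number $O(n\rho^{-\eps})$. In particular the crossing number is $O(n)$. Theorem~\ref{thm:lln} says that every prime knot $K$ has a finite, positive knotting rate $\lambda_K$, and that
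\[
\frac{\phi(\gamma_n)}{n}\longrightarrow\sum_{K\text{ prime}}\lambda_K\,\phi(K)
\]
for every additive knot invariant $\phi$ bounded by a multiple of the crossing number. Here $\gamma_n$ is the random $n$-gon, and the convergence is in $L^1$ at a polynomial rate.

The proof finds connected sums at all scales. We look for vertices near which the future of the projected polygon lies to the right of its past. The arcs between consecutive such vertices, which we call \emph{beads}, are nested, and each can be split off as a summand. Splitting off a bead removes from the large-scale diagram every edge that its projection surrounds (Proposition~\ref{prop:sum}). A typical edge is surrounded in this way within $N$ steps, except with probability $O(N^{-\delta})$ (Proposition~\ref{prop:good}). This small power turns the harmonic series responsible for the logarithm into a convergent one.

Cut points of Brownian motion and of simple random walk were studied by Burdzy~\cite{Bur} and Lawler~\cite{Law}. A straight line cannot cut a planar Brownian path~\cite{BB}, so our separating line must turn slightly from one scale to the next. That idea is modelled on Burdzy's work, and the second moment method for cut times is standard. We need a version for polygonal walks with control of the geometry, and prove it in Section~\ref{sec:cut}.

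Our results describe a typical polygon. They do not cover self-avoiding polygons or polygons conditioned on their knot type, so they do not prove the knot entropy conjecture discussed in~\cite{XTDW,CDSSU}.

\section{Random polygons and their prime decompositions}\label{sec:setup}

In this section we define the measures, state the main theorems, and collect some elementary estimates.

\subsection{Measures on Polygon Space}

\begin{definition}
A probability measure $\mu$ on $\R^3$ is \emph{admissible} if it is invariant under rotations and a vector $\xi$ with law $\mu$ satisfies $\E|\xi|^{-1}<\infty$ and $\E e^{a|\xi|}<\infty$ for some $a>0$.
\end{definition}

We fix such a $\mu$, scaled so that each coordinate of $\xi$ has variance $1$. The letters $C$ and $c$ denote positive constants depending only on $\mu$, and $n$ is always large. The \emph{free walk} $S$ has $S(0)=0$ and independent steps $\xi_k=S(k)-S(k-1)$, $k\in\mathbb Z$, of law $\mu$. It is linear between integer times. Let $\pi$ be the projection to the $xy$-plane.

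The characteristic function of $\mu$ at $\theta$ is $\E[\sin(|\theta||\xi|)/(|\theta||\xi|)]=O(1/|\theta|)$, so its fourth power is integrable. Hence for $k\ge4$ the vector $S(k)$ has a continuous density $G_k$, and the local central limit theorem says that $k^{3/2}G_k(\sqrt k\,\cdot)$ converges uniformly to the standard Gaussian density. In particular $G_k\le Ck^{-3/2}$. Likewise $\pi S(k)$ has density at most $C/k$.

The \emph{random polygon} $\gamma_n\colon[0,n]\to\R^3$ is the walk conditioned on $S(n)=0$. We use only two properties of its law (cf.~\cite[Section~2]{CGKS}). It is invariant under rotations, and any $j\le n-4$ of its edges have joint density
\begin{equation}\label{eq:density}
G_{n-j}(-\xi_1-\dots-\xi_j)/G_n(0)
\end{equation}
with respect to $\mu^{\otimes j}$.

The uniform measure on a sphere gives equilateral polygons, and a Gaussian $\mu$ gives Gaussian polygons. The density proportional to $e^{-|\xi|/2}/|\xi|$ is also admissible. By~\cite[Section~3]{CGKS}, it gives every scale-invariant function of a polygon the same expectation as the symmetric measure does. So all our results hold for the symmetric measure.

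\subsection{The Main Theorems}

Knots are oriented. We write $[\gamma]$ for the knot type of a polygon, $\crn$ for the minimal crossing number, and $m_K$ for the number of prime summands of type $K$. Sums over $K$ run over prime knots. We use Schubert's unique factorization theorem~\cite{BZ}, and Lackenby's theorem~\cite{Lac} that every knot $J$ satisfies
\begin{equation}\label{eq:lackenby}
\crn(J)\le\sum_K m_K(J)\crn(K)\le152\crn(J).
\end{equation}

Call an arc between two vertices of a polygon \emph{isolated} if some vertical solid cylinder $D\times[z_1,z_2]$, with $D$ a topological disk, meets the polygon in just that arc and short pieces of the two adjacent edges, which leave through the side of the cylinder. The arc \emph{ties} the knot obtained by joining its ends along the side. The projection of the arc, closed up with no further crossings, is a diagram of this knot.

\begin{theorem}\label{thm:loc}
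There are $\eps>0$ and $C$ with the following properties.
\begin{enumerate}
\item[(i)] For each $1\le\rho\le n$ we can write $[\gamma_n]=J_1\#\cdots\#J_k\#J$, where $J_1,\dots,J_k$ are tied in non-overlapping isolated arcs of at most $\rho$ edges, and
\[
\E\crn(J)\le Cn\rho^{-\eps}.
\]
\item[(ii)] $\E\sum_K m_K(\gamma_n)\crn(K)^{1+\eps}\le Cn$. In particular $\E\crn(\gamma_n)\le Cn$, and the largest crossing number of a prime summand of $\gamma_n$ has expectation at most $Cn^{1/(1+\eps)}$.
\end{enumerate}
\end{theorem}

A real-valued knot invariant $\phi$ is \emph{additive} if $\phi(J\#J')=\phi(J)+\phi(J')$.

\begin{theorem}\label{thm:lln}
There are $\eps>0$, $C$, and numbers $\lambda_K>0$ with $\sum_K\lambda_K\crn(K)^{1+\eps}<\infty$, such that every additive invariant $\phi$ with $|\phi(K)|\le\crn(K)$ for all prime $K$ satisfies
\[
\E\left|\frac{\phi(\gamma_n)}{n}-\sum_K\lambda_K\phi(K)\right|\le Cn^{-\eps}.
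\]
In particular $m_K(\gamma_n)/n\to\lambda_K$ in $L^1$ for every prime knot $K$.
\end{theorem}

\begin{corollary}\label{cor:invariants}
Let $\Lambda=\sum_K\lambda_K\crn(K)\in(0,\infty)$. For every $\kappa>0$, with probability tending to $1$,
\[
(\Lambda/152-\kappa)\,n\le\crn(\gamma_n)\le(\Lambda+\kappa)\,n.
\]
Each of the following, divided by $n$, converges in $L^1$ to a finite positive constant: the number of prime summands, the genus, the bridge number, the braid index, the logarithm of the determinant, and the simplicial volume of the complement.
\end{corollary}

\subsection{Elementary Estimates}

Let $Q(p,r)$ be the closed axis-parallel cube with center $p$ and side $2r$, and let $Q(r)=Q(0,r)$. A \emph{path} is an open or closed polygonal path with its vertices at integer times. Edge $i$ is the image of $[i-1,i]$. A path is \emph{generic} if it is embedded, has no vertical edge, and the only multiple points of its projection are transverse double points away from the vertices. We record such a \emph{crossing} by its two times $\{u,v\}$.

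\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] Any $j\le3n/4$ edges of $\gamma_n$ have joint law at most $C\mu^{\otimes j}$. For fixed $j$, this law tends to $\mu^{\otimes j}$ in total variation as $n\to\infty$.
\item[(b)] Almost surely $\gamma_n$ and all finite pieces of $S$ are generic.
\item[(c)] Let $\rho\ge1$ and $w\ge4$. The probability that $Q(\gamma_n(i),\rho)$ meets an edge other than the $w$ edges on either side of vertex $i$ is at most $C\rho^3w^{-1/2}$.
\item[(d)] Let $Y_i(N)$ be the number of crossings of edge $i$ of $\gamma_n$ with edges at cyclic distance at most $N$ from it. Then $\E Y_i(N)^2\le C\log^6(2N)$ for $N\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from~\eqref{eq:density}, the local limit theorem and Scheff\'e's lemma. Every edge can be reached from a given edge within $n/2$ steps in one direction or the other. So (a) reduces the embeddedness in (b), and the estimates (c) and (d), to the free walk.

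The free walk is almost surely embedded, because each step is nonzero and has a uniformly random direction given the earlier ones. Genericity follows from rotational invariance. For $k\ge4$ and any point $p$,
\begin{equation}\label{eq:hit}
\Prob\big(S[k,k+1]\cap Q(p,\rho)\ne\emptyset\big)\le\Prob\big(|S(k)-p|\le2\rho+|\xi_{k+1}|\big)\le C\rho^3k^{-3/2}.
\end{equation}
Summing over $k\ge w$ gives (c).

For (d), consider the edge $S[-1,0]$ and the next $N$ edges. Put $\ell=1+(3/a)\log(2N)$. These edges are all shorter than $\ell$, except with probability $O(N^{-2})$, and that event contributes $O(1)$ to the second moment. Otherwise the number of crossings is at most the number of $k\in[0,N)$ with $|\pi S(k)|\le2\ell$. Any disk of radius $2\ell$ contains $\pi S(k)$ with probability at most $C\ell^2/(k+1)$. By the Markov property, this count has second moment at most $C(\ell^2\log(2N))^2$.
\end{proof}

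\section{Beads and connected sums}\label{sec:beads}

This section is deterministic. We decompose the knot type of a generic path $\gamma(t)=(x(t),y(t),z(t))$ into summands, and bound their crossing numbers using only some of the crossings of $\pi\gamma$.

\begin{definition}
Let $0<r\le\infty$. An integer $t$ in the interior of the parameter interval is an \emph{$r$-cut time} if, for all $u\le t\le v$ with $u\ne v$ and $\gamma(u),\gamma(v)\in Q(\gamma(t),r)$,
\[
y(u)=y(v)\quad\Longrightarrow\quad x(u)<x(v).
\]
Let $r\in\{1,2,4,\dots\}$. An interval $I=[s,t]$ is a \emph{bead of scale $r$} if $s<t$ are consecutive $r$-cut times and $\gamma(I)$ fits in an axis-parallel cube of side $r/2$. We write $r(I)$ for the least scale of a bead $I$, and $|I|=t-s$.
\end{definition}

For a closed interval $I$, let the \emph{hull} $H(I)$ be the union of $\pi\gamma(I)$ and the bounded components of its complement in the plane. Put $Z(I)=H(I)\times z(I)$. This set lies in the bounding box of $\gamma(I)$. Both $H(I)$ and $Z(I)$ increase with $I$.

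\begin{lemma}\label{lem:beads}
Let $I=[s,t]$ and $I'=[s',t']$ be beads.
\begin{enumerate}
\item[(a)] Either one contains the other or their interiors are disjoint. If $I'\subset I$, then $r(I')\le r(I)$.
\item[(b)] The path meets $Z(I)$ exactly in $\gamma(I)$. Near $\gamma(s)$ and $\gamma(t)$, the adjacent edges project outside $H(I)$ apart from their endpoints.
\item[(c)] If $t\le s'$, then $Z(I)\cap Z(I')$ lies in the vertical line through a vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
An $r$-cut time is an $r'$-cut time for every $r'\le r$. This gives (a).

Every point of $H(I)$ has points of $\pi\gamma(I)$ weakly to its left and weakly to its right on its horizontal line. So if $v>t$ and $\gamma(v)\in Q(\gamma(t),r(I))$, the cut condition at $t$ shows that $\pi\gamma(v)\notin H(I)$. This cube contains $Z(I)$. The same argument applies to times before $s$, and (b) follows.

For (c), suppose $p\in Z(I)\cap Z(I')$, and say $r(I)\ge r(I')$. Then $\gamma(I)$ and $\gamma(I')$ both lie in $Q(\gamma(t),r(I))$. Choose $u\in I$ with $\pi\gamma(u)$ weakly to the right of $\pi p$, and $v\in I'$ with $\pi\gamma(v)$ weakly to its left. The cut condition forces $u=v=t$, so $\pi p=\pi\gamma(t)$. If $r(I)<r(I')$, use the cut condition at $s'$ instead.
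\end{proof}

When $\gamma\colon[0,n]\to\R^3$ is closed, let $\mathcal B$ be the set of beads together with the \emph{root} $[0,n]$. When $\gamma$ is open, let $\mathcal B$ be the set of beads.

\begin{definition}
A crossing $\{u,v\}$ is \emph{hidden} if some bead $I$ contains exactly one of $u,v$ and the crossing point lies in the interior of $H(I)$. Otherwise it is \emph{exposed}. For $I\in\mathcal B$, let $X_I$ be the number of exposed crossings $\{u,v\}$ for which $I$ is the smallest member of $\mathcal B$ containing both $u$ and $v$.
\end{definition}

\begin{proposition}\label{prop:sum}
The arc $\gamma(I)$ is isolated for every bead $I$. Let $K[I]$ be the knot it ties, and let $K[0,n]=[\gamma]$ for the root. There are unique knots $K_I$, for $I\in\mathcal B$, such that
\begin{equation}\label{eq:sum}
K[I]=\mathop{\#}_{I'\in\mathcal B,\ I'\subset I}K_{I'}\qquad\text{for all }I\in\mathcal B.
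\end{equation}
They satisfy $\crn(K_I)\le X_I$.
\end{proposition}

\begin{proof}
Let $I=[s,t]$ be a bead. The hull $H(I)$ is a connected planar polyhedron with connected complement. So its boundary is a connected subgraph of $\pi\gamma(I)$, and its regular neighborhoods are disks. By Lemma~\ref{lem:beads}(b), a slight enlargement of $z(I)$ and a much thinner regular neighborhood $D$ of $H(I)$ give a cylinder $B(I)$ showing that $\gamma(I)$ is isolated. We may take $B(I')\subset B(I)$ when $I'\subset I$.

The points $\pi\gamma(s)$ and $\pi\gamma(t)$ lie in $\partial H(I)$. Join them by a simple path in $\partial H(I)$, and lift this path to $\gamma(I)$, inserting a vertical segment wherever it turns at a crossing. We call the resulting arc $\alpha_I\subset Z(I)$ the \emph{shortcut} of $I$. It begins and ends along the first and last edges of $\gamma(I)$. Together with the short pieces of the adjacent edges, it lies in the vertical disk over a simple arc in $D$. Hence it is unknotted in $B(I)$.

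Now process the beads in order of increasing length. At the step for $I$, replace the arc of the current path between $\gamma(s)$ and $\gamma(t)$ by $\alpha_I$. We claim that, until $I$ is processed, the current path meets $Z(I)$ in exactly this arc. Indeed, the current path consists of pieces of $\gamma$, to which Lemma~\ref{lem:beads}(b) applies, and vertical segments belonging to processed beads $I'$. If $I'\subset I$, these segments are part of the arc. Otherwise they miss $Z(I)$ by Lemma~\ref{lem:beads}(c), because they lie over crossings and not over vertices. So every replacement gives an embedded path, and we may take $B(I)$ thin enough to isolate the arc at all these stages.

Let $K_I$ be the knot tied in $B(I)$ just before the step for $I$. For the root, let it be the knot type of the final polygon. Replacing an arc in a ball by an unknotted one removes a summand. So the step for $I'$ removes $K_{I'}$ from the knot of each larger $I\in\mathcal B$, and does not affect the arcs of the other unprocessed beads. This proves~\eqref{eq:sum}. Uniqueness follows from unique factorization.

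Finally, $K_I$ has a diagram obtained from $\pi\gamma(I)$ by replacing each maximal bead $I'\subsetneq I$ by its shortcut. The vertical segments can be tilted without creating crossings, since no third strand passes over or under them. A crossing of this diagram is therefore a crossing $\{u,v\}$ of $\gamma$. Shortcuts have simple projections, so $u$ and $v$ do not lie in the same $I'$. Thus $I$ is the smallest member of $\mathcal B$ containing both. A bead $I''$ containing just one of them lies in some $I'$. The crossing point is then on $\partial H(I')$, so it is not in the interior of $H(I'')\subset H(I')$. Hence the crossing is exposed, and $\crn(K_I)\le X_I$.
\end{proof}

\section{Cut times of random walks}\label{sec:cut}

Our aim in this section is to show that a typical edge is surrounded by a short bead.

\begin{definition}
A positive integer $N$ is \emph{good} for the vertex $i$ of a path $\gamma$ if there is a bead $I$ with $r(I)\le N$ and
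\[
[i-N^{1/100},\,i+N^{1/100}]\subset I\subset[i-N,\,i+N],
\]
such that $\pi\gamma[i-1,i]$ lies in the interior of $H(I)$.
\end{definition}

\begin{proposition}\label{prop:good}
There is $\delta>0$ such that, whenever $N\le n/4$ and $N\le i\le n-N$, the integer $N$ is good for the vertex $i$ of $\gamma_n$ with probability at least $1-CN^{-\delta}$.
\end{proposition}

We will often use the following \emph{tube estimate}, a consequence of Donsker's theorem and the full support of Wiener measure. Fix $\kappa>0$ and a continuous $f\colon[0,1]\to\R^3$ with $f(0)=0$. For large $R$ and $R^2/4\le m\le R^2$, the probability that $|S(u)-Rf(u/m)|<\kappa R$ for all $u\in[0,m]$ is bounded below by a positive constant.

\subsection{Cut Times at a Single Scale}

Let $e_1=(1,0,0)$, and let $U$ be the set of unit vectors $\nu$ in the $xy$-plane with $|\nu-e_1|\le1/100$. For an integer $L\ge3$ and $\nu\in U$, let $\mathcal A_\nu$ be the open set of continuous $w\colon[0,1]\to\R^3$ with $w(0)=0$ such that
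\begin{equation}\label{eq:A}
\nu\cdot w>-\frac1{4L}\ \text{ on }[0,1],\qquad|w|<2\ \text{ on }[0,1],\qquad|w(1)-e_1|<\frac1{10}.
\end{equation}

\begin{lemma}\label{lem:brownian}
For some $L$, the probability that two independent Brownian motions lie in a common $\mathcal A_\nu$, $\nu\in U$, is greater than $2L^{-2}$.
\end{lemma}

\begin{proof}
By the reflection principle, the first condition in~\eqref{eq:A} has probability at least $c/L$. Conditioned on it, $\nu\cdot w$ converges in law to the Brownian meander as $L\to\infty$~\cite{DIM}, while the orthogonal components remain independent Brownian motions. The limit gives positive probability to the open event $\{\max|w|<2,\ |w(1)-\nu|<1/20\}$. So $\Prob(\mathcal A_\nu)\ge c_0/L$ for large $L$, where $c_0>0$ does not depend on $\nu$ by rotational invariance.

Fix $\nu\ne\nu'$. On $\mathcal A_\nu\cap\mathcal A_{\nu'}$, a rescaled planar Brownian motion stays for time $L^2$ in a fixed wedge of angle $\beta<\pi$. Spitzer~\cite{Spi} showed that the exit time from such a wedge has a finite $p$th moment for $p<\pi/(2\beta)$. Taking $p>1/2$ gives $\Prob(\mathcal A_\nu\cap\mathcal A_{\nu'})=o(1/L)$.

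Now fix $M$ distinct vectors in $U$, where $Mc_0^2\ge3$. By inclusion--exclusion, the probability in the lemma is at least $Mc_0^2L^{-2}-o(L^{-2})$.
\end{proof}

\begin{lemma}\label{lem:cut}
For every large integer $R$, with probability at least $c$ the path $S[0,R^2]$ has an $\infty$-cut time $t$ such that, in coordinates centered at $S(t)$,
\begin{enumerate}
\item[(i)] the path lies in $Q(32R)$;
\item[(ii)] $x\le R$ before time $t$, and $x\ge-R$ after it;
\item[(iii)] $x(0)\le-30R$ and $x(R^2)\ge30R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $L$ as in Lemma~\ref{lem:brownian}, and let $b$ be a large integer. Put $a_j=bL^j$ and $n_j=a_0^2+\dots+a_j^2$, with $n_{-1}=0$. For an integer $t$, the two \emph{arms} at $t$ are
\[
m\mapsto S(t+m)-S(t)\qquad\text{and}\qquad m\mapsto S(t)-S(t-m),\qquad m\ge0.
\]
They are independent free walks. The \emph{$j$th shell} at $t$ consists of the parts of both arms with $n_{j-1}\le m\le n_j$. Translate these two parts to start at the origin, and divide space by $a_j$ and time by $a_j^2$.

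For $j\ge1$, call the shell \emph{open} if both rescaled parts lie in a common $\mathcal A_{\nu_j}$. By Donsker's theorem, this has probability at least $2L^{-2}$ once $b$ is large. Call the $0$th shell open if both rescaled parts satisfy the last two conditions of~\eqref{eq:A} and have $x>0$ at all positive times. In that case put $\nu_0=e_1$. This event has positive probability for large $b$: take $\ell>0$ in the support of $|\xi|$, and use steps close to $(1/b,\pm\sqrt{\ell^2-b^{-2}},0)$ with alternating signs. We now fix $b$.

Choose $k$ with $a_k\le R/10<a_{k+1}$. Let $t$ range over the $T=a_k^2$ consecutive integers starting at $\lfloor R^2/2\rfloor$. Beyond the $k$th shell, each arm has between $R^2/4$ and $R^2$ further steps inside $[0,R^2]$. Call $t$ \emph{successful} if its shells $0,\dots,k$ are open and each of these two outer parts, translated to start at the origin, stays in $\{x>-a_k/2\}$, has norm less than $31R$, and ends with $x>30R$. Let $q_j$ be the probability that shells $0,\dots,j$ are open, with $q_{-1}=1$. By the tube estimate, $t$ is successful with probability at least $cq_k$.

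\emph{A successful $t$ has the required properties.} A point $p$ of an arm in shell $j$ has $|p|\le2(a_0+\dots+a_j)\le3a_j$. Completing shell $i$ increases $\nu\cdot p$ by at least $0.8a_i$, for every $\nu\in U$. So $\nu_j\cdot p\ge a_{j-1}/2$ if $j\ge1$, and $\nu_0\cdot p\ge0$ if $j=0$. For $j\ge 1$, a point $p'$ of either arm in a shell $i<j$ satisfies
\[
\nu_j\cdot p'\ge\nu_i\cdot p'-\tfrac{2}{100}\cdot3a_{j-1}\ge-0.06\,a_{j-1}.
\]
Now let $u\le t\le v$ with $u\ne v$, and suppose both times lie in the shells. Then $S(v)-S(u)=p+p'$ for points $p,p'$ on the two arms. If $j$ is the larger of their shell indices, the bounds above give $\nu_j\cdot(S(v)-S(u))>0$. For $j=0$ this holds by the definition of an open shell. Since $\nu_j$ is horizontal with positive first coordinate, $y(u)=y(v)$ implies $x(u)<x(v)$.

All points of the arms in the shells have $x\ge-0.03a_k$, and all points of the outer parts have $x\ge0.4a_k$. So $x(u)<x(v)$ whenever $u$ or $v$ lies in an outer part. Thus $t$ is an $\infty$-cut time, and (i)--(iii) follow from the same bounds.

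\emph{A successful $t$ exists with probability at least $c$.} Let $V$ be the number of successful times, so $\E V\ge cTq_k$. For $t\le t'$, let $j\ge-1$ be the largest index with $2n_j\le t'-t$. Then $j<k$, and $t'-t+n_j<3n_{j+1}\le n_{j+2}$. So the shells of index at most $j$ at $t$, those of index at most $j$ at $t'$, and those of index at least $j+3$ at $t$ use disjoint sets of steps. The probability that $t$ and $t'$ are both successful is therefore at most
\[
\frac{q_j^2\,q_k}{q_{\min(j+2,k)}}\le Cq_jq_k\le Cq_k^2\left(\frac{L^2}{2}\right)^{k-j}.
\]
At most $2n_{j+1}T\le CT^2L^{-2(k-j)}$ pairs have a given value of $j$. Hence
\[
\E V^2\le CT^2q_k^2\sum_{j<k}2^{-(k-j)}\le C(\E V)^2,
\]
and $\Prob(V>0)\ge(\E V)^2/\E V^2\ge c$.
\end{proof}

\subsection{Beads Around a Typical Edge}

The function $1/\max(|p|,\rho)$ is superharmonic on $\R^3$, and the steps are rotationally invariant. So this function of the walk is a supermartingale, and
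\begin{equation}\label{eq:return}
\Prob\big(\text{a walk started at $p$ ever has a vertex of norm at most }\rho\big)\le\rho/|p|.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
We may assume that $N$ is large. In the first three steps we consider the vertex $0$ of the free walk.

\emph{Step 1: a trial at radius $R$.} Let $R$ be a large integer. Let $\tau^+>0$ and $\tau^-<0$ be the first integer times in each direction at which $S$ is outside $Q(R)$, and suppose that $S(\tau^\pm)\in Q(2R)$. Let $E$ be the event that the walk continues as follows, in stages of $R^2$ steps each.
\begin{enumerate}
\item The stage following $\tau^+$ stays in $Q(10R)$. It contains times $u_0<v_0$ such that $\pi S[u_0,v_0]$ is a closed loop which avoids the square $[-3R,3R]^2$ and winds around it.
\item The next stage satisfies the conclusion of Lemma~\ref{lem:cut}, with cut time $t$. So does the stage preceding $\tau^-$, with cut time $s$.
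\item One more stage is added at each end, and both stay in $Q(2\cdot10^4R)$. The forward one has $x\ge x(t)+29R$ throughout, and $x>10^4R$ at its far end. The backward one has $x\le x(s)-29R$ throughout, and $x<-10^4R$ at its far end.
\end{enumerate}
Let $F$ be the event that no vertex beyond these stages has norm at most $2000R$. For (1), use a tube around a fixed curve whose projection crosses itself transversally. By the tube estimate, Lemma~\ref{lem:cut} and~\eqref{eq:return}, there is a constant $p_0>0$ such that $E\cap F$ has conditional probability at least $p_0$ given $S[\tau^-,\tau^+]$.

\emph{Step 2: a successful trial gives a bead.} Suppose that $E\cap F$ holds, that the stages lie inside $(-N,N)$, and that all edges of $S[-N,N]$ are shorter than $R$. Let $r$ be the power of two in $[300R,600R)$. Lemma~\ref{lem:cut} gives
\[
x(t)\ge20R,\qquad x(s)\le-28R,\qquad S[s,t]\subset Q(74R).
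\]
By $F$, no edge of $S[-N,N]$ beyond the stages meets $Q(S(s),r)$ or $Q(S(t),r)$.

We check the cut condition at $t$. Within the stages, all points before the stage containing $t$ have $x\le10R$, and all points after $t$ have $x\ge19R$. The stage containing $t$ has $x\le x(t)+R$ before $t$, while the last stage has $x\ge x(t)+29R$. The remaining pairs lie in the stage containing $t$, where Lemma~\ref{lem:cut} applies. So $t$ is an $r$-cut time of $S[-N,N]$. The same reasoning applies to $s$: all points before $s$ have $x\le-27R$, and all points after the stage containing $s$ have $x\ge-12R$.

There is no $r$-cut time in $[\tau^-,v_0]$. For times in $[u_0,v_0]$, the pair $(u_0,v_0)$ violates the condition. For times in $[\tau^-,u_0]$, the loop has a point to the left of $\pi S(\tau^-)$ on the same horizontal line. So $[\tau^-,v_0]$ lies between two consecutive $r$-cut times in $[s,t]$. These bound a bead $I$ of scale $r$. It contains the loop, so the interior of $H(I)$ contains $\pi S[\tau^-,\tau^+]$.

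\emph{Step 3: repeated trials.} Put $A=10^5$ and $R_j=A^j\lceil N^{1/50}\rceil$. Let $\tau_j^\pm$ be the exit times for radius $R_j$, and let $\mathcal F_j$ be generated by $S[\tau_j^-,\tau_j^+]$. Say that trial $j$ \emph{succeeds} if either $S(\tau_j^\pm)$ are not both in $Q(2R_j)$, or $E\cap F$ holds with $R=R_j$. The first alternative is a formality which we exclude below.

If trial $j$ fails, let $j'>j$ be the first index for which the failure is visible in $S[\tau_{j'}^-,\tau_{j'}^+]$. If it succeeds, put $j'=\infty$. The event $E$ is decided by $\mathcal F_{j+1}$, so a failure seen later is a return to the ball of radius $2000R_j$. By Step~1 and~\eqref{eq:return},
\[
\Prob(j'<\infty\mid\mathcal F_j)\le1-p_0,\qquad\Prob(j+k<j'<\infty\mid\mathcal F_j)\le4000A^{-k}\quad(k\ge1).
\]
Hence there is a constant $\theta>1$ with $\E[\theta^{j'-j};\,j'<\infty\mid\mathcal F_j]\le1-p_0/2$.

Define stopping times by $j_0=0$ and $j_{m+1}=j_m'$. Then $\E[\theta^{j_m};\,j_m<\infty]\le(1-p_0/2)^m$. So almost surely there is a last finite one, $j_*$. Trial $j_*$ succeeds, and $\E\theta^{j_*}\le2/p_0$. By Markov's inequality, $R:=R_{j_*}\le N^{1/20}$ except with probability $O(N^{-\delta})$, for some $\delta\in(0,1/5)$.

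Except with probability $O(1/N)$, all edges of $S[-N,N]$ are shorter than $N^{1/200}$, and $S(\pm N)\notin Q(AN^{1/20})$. On these events the formal alternative does not occur, the stages lie inside $(-N,N)$, and $|\tau_{j_*}^\pm|\ge N^{1/100}$. By Step~2, $N$ is good for the vertex $0$ of the path $S[-N,N]$, with a bead of scale $r\le600N^{1/20}\le N^{1/10}$.

\emph{Step 4: closing the polygon.} By Lemma~\ref{lem:basic}(a), the same conclusion holds for the path $\gamma_n[i-N,i+N]$, except with probability $O(N^{-\delta})$. Its bead is also a bead of $\gamma_n$, provided that no other edge meets $Q(\gamma_n(i),2N^{1/10})$. By Lemma~\ref{lem:basic}(c), this fails with probability $O(N^{3/10-1/2})$.
\end{proof}

\section{Expected crossing number of random polygons}\label{sec:crossing}

We now count the exposed crossings of $\gamma_n$. Define $\size(I)=\min\{n,\max(|I|,r(I))\}$ for a bead, and let the root have size $n$. By Lemma~\ref{lem:beads}(a), size increases with $I$.

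\begin{proposition}\label{prop:moment}
There is $\eta\in(0,1)$ such that $\E\sum_{I\in\mathcal B}X_I\size(I)^\eta\le Cn$.
\end{proposition}

\begin{proof}
Let $T_i$ be the least power of two $N$ such that both $N$ and $N^{100}$ are good for vertex $i$. Put $T_i=n$ if there is none.

Consider an exposed crossing on edge $i$, and suppose that such an $N=T_i$ exists. The bead provided for $T_i$ must contain the other time of the crossing, since otherwise it would hide the crossing. So both times lie in $[i-T_i,i+T_i]$, which is contained in the bead provided for $T_i^{100}$. The crossing is therefore counted in some $X_I$ with $\size(I)\le2T_i^{100}$. This size bound is trivial when $T_i=n$. Hence
\begin{equation}\label{eq:count}
\sum_{I\in\mathcal B}X_I\size(I)^\eta\le\sum_{i=1}^nY_i(T_i)\,(2T_i^{100})^\eta.
\end{equation}

Choose $i$ uniformly from $\{1,\dots,n\}$, independently of $\gamma_n$. For $1\le N\le n$, let $N'$ be the largest power of two not exceeding $\min(N,n^{1/200})$. With probability $1-O(n^{-1/2})$, the index $i$ is at least $\sqrt n$ from both $0$ and $n$. So Proposition~\ref{prop:good}, applied to $N'$ and $(N')^{100}$, gives
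\[
\Prob(T_i>N)\le C(N')^{-\delta}+Cn^{-1/2}\le CN^{-\delta/200}.
\]
Split the expectation of~\eqref{eq:count} according to the power of two $N\le2n$ with $N/2<T_i\le N$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:basic}(d), it is at most
\[
Cn\sum_{N=1,2,4,\dots}N^{100\eta}\,\log^3(2N)\,N^{-\delta/400}.
\]
The series converges when $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Take $\eps=\eta/2$. For (i), use the maximal beads among those with $|I|\le\rho$. By Proposition~\ref{prop:sum} they are isolated, and $[\gamma_n]$ is the sum of the knots they tie and a knot $J$. This $J$ is the sum of the remaining $K_I$, all of which have $\size(I)\ge\rho$. So
\[
\crn(J)\le\rho^{-\eta}\sum_{I}X_I\size(I)^\eta,
\]
and Proposition~\ref{prop:moment} applies.

For (ii), note that $X_I\le|I|^2\le\size(I)^2$. By~\eqref{eq:lackenby} and Proposition~\ref{prop:sum},
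\[
\sum_Km_K(\gamma_n)\crn(K)^{1+\eps}\le\sum_I(152X_I)^{1+\eps}\le C\sum_IX_I\size(I)^\eta.
\]
Now take expectations. The bound on the largest summand follows from Jensen's inequality.
\end{proof}

One consequence is that the knot type of a random polygon carries a vanishing amount of information per edge.

\begin{corollary}
There is a set of at most $\exp\big(Cn/(\log n)^{\eps/2}\big)$ knot types which contains $[\gamma_n]$ with probability tending to $1$. In particular, the most likely knot type has probability $e^{-o(n)}$.
\end{corollary}

\begin{proof}
There are at most $e^{C_0x}$ knot types with crossing number at most $x$, for $x\ge1$ and some constant $C_0$~\cite{Wel}. Take $x=(\log n)/(2C_0)$. There are then at most $\sqrt n$ primes with $\crn(K)\le x$, and each occurs at most $n^2$ times. By Theorem~\ref{thm:loc}(ii), with probability tending to $1$ the sum of all other prime summands has crossing number at most $nx^{-\eps/2}$. This leaves at most $(n^2+1)^{\sqrt n}\exp(C_0nx^{-\eps/2})$ possibilities.
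\end{proof}

\section{Knotting rates}\label{sec:rates}

It remains to prove Theorem~\ref{thm:lln}. We first approximate an additive invariant by a sum of local terms, and then show that every prime knot occurs at a positive rate.

\begin{proposition}\label{prop:limit}
Let $\phi$ be additive, with $|\phi(K)|\le\crn(K)$ for prime $K$. There is a number $\lambda(\phi)$ such that $\E|\phi(\gamma_n)/n-\lambda(\phi)|\le Cn^{-\eta/20}$, where $C$ does not depend on $\phi$.
\end{proposition}

\begin{proof}
Let $\rho$ be an integer with $2\le\rho\le n^{1/20}$, and put $w=\rho^{12}$. For a vertex $s$, let $h(s)$ be the sum of $\phi(K_I)$ over the beads $I$ of $\gamma_n$ with left endpoint $s$, $|I|\le\rho$ and $r(I)\le\rho$. By~\eqref{eq:lackenby} we have $|\phi(K_I)|\le152X_I$. An arc of $\rho$ edges has at most $\rho^2$ crossings, so $|h(s)|\le152\rho^2$. By Propositions~\ref{prop:sum} and~\ref{prop:moment},
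\[
\E\Big|\phi(\gamma_n)-\sum_sh(s)\Big|\le Cn\rho^{-\eta}.
\]

For $w\le s\le n-w$, define $\tilde h(s)$ in the same way for the open path $\gamma_n[s-w,s+w]$. It is a fixed function of $2w$ consecutive edges, and $|\tilde h(s)|\le152\rho^2$. Suppose that no other edge meets $Q(\gamma_n(s),2\rho)$. Then this path and $\gamma_n$ have the same beads of the kind counted in $h(s)$. These contain the same smaller beads by Lemma~\ref{lem:beads}(a), and so have the same knots $K_I$ by~\eqref{eq:sum}. Thus $h(s)=\tilde h(s)$. By Lemma~\ref{lem:basic}(c),
\[
\E|h(s)-\tilde h(s)|\le C\rho^2\cdot\rho^3w^{-1/2}=C/\rho.
\]

Let $\lambda_\rho$ be the mean of $\tilde h$ for the free walk. It does not depend on $n$. Split the range of $s$ into two halves. Each half involves at most $3n/4$ edges, so by Lemma~\ref{lem:basic}(a) we may estimate it using the free walk. There, terms more than $2w$ apart are independent, so the sum of $\tilde h(s)-\lambda_\rho$ over either half has variance at most $Cnw\rho^4$. Including the $O(w)$ vertices near the ends, we obtain
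\[
\E\left|\frac{\phi(\gamma_n)}n-\lambda_\rho\right|\le C\left(\rho^{-\eta}+\rho^{-1}+\frac{\rho^{14}}{n}+\frac{\rho^8}{\sqrt n}\right)\le C\rho^{-\eta}.
\]
Using one large $n$ for two values $\rho\le\rho'$ shows that $|\lambda_\rho-\lambda_{\rho'}|\le C\rho^{-\eta}$. So $\lambda_\rho$ converges to a limit $\lambda(\phi)$, and taking $\rho=\lfloor n^{1/20}\rfloor$ completes the proof.
\end{proof}

Put $\lambda_K=\lambda(m_K)$. The next proof is a form of the local knot argument of~\cite{DPS,Diao}.

\begin{proposition}\label{prop:positive}
For every prime knot $K$ we have $\lambda_K>0$.
\end{proposition}

\begin{proof}
Take $\ell>0$ in the support of $|\xi|$. Inscribe a polygon in a large copy of a smooth long knot of type $K$. This gives an infinite path with edges of length $\ell$ which meets a round ball $B$, centered at the origin, in one arc of type $K$, and follows the $x$-axis outside $B$. We may assume that no vertex lies on $\partial B$. Let $\beta$ be a piece of this path with $k$ edges, extending far beyond $3B$ in both directions.

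Say that the \emph{pattern occurs} at a vertex $s$ of a path $\gamma$ if, after we translate $\gamma(s)$ to the start of $\beta$, the next $k$ edges are so close to $\beta$ that they meet $B$ in one arc of type $K$, and no other edge meets $3B$.

For a free walk started at $p$, the expected number of edges meeting $3B$ tends to $0$ as $|p|\to\infty$. This follows from~\eqref{eq:hit} and dominated convergence. So if $\beta$ is long enough, the pattern occurs at the vertex $0$ of the free walk with some probability $p_1>0$.

Now consider $\gamma_n$. By Lemma~\ref{lem:basic}(c), we can fix $w$ so that the edges outside a window of $w$ edges on either side of $s$ meet the translated $3B$ with probability at most $p_1/4$. By Lemma~\ref{lem:basic}(a), for large $n$ the pattern occurs within the window with probability at least $p_1/2$. So it occurs in $\gamma_n$ at each $s\in[0,n-k]$ with probability at least $p_1/4$.

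Occurrences at least $k$ steps apart have disjoint copies of $B$. Otherwise one ball would lie in the triple of the other, which its arc avoids. Disjoint balls give separate summands, so $\E m_K(\gamma_n)\ge p_1(n-k)/(4k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lln}]
Let $\eps$ be as in Theorem~\ref{thm:loc}. Part (ii) of that theorem and Fatou's lemma give $\sum_K\lambda_K\crn(K)^{1+\eps}<\infty$. They also give, for $x\ge1$,
\[
\E\Big|\phi(\gamma_n)-\sum_{\crn(K)\le x}m_K(\gamma_n)\phi(K)\Big|\le Cnx^{-\eps}.
\]
The sum here is finite. Divide by $n$, and let first $n$ and then $x$ tend to infinity. This shows that $\lambda(\phi)=\sum_K\lambda_K\phi(K)$. After decreasing $\eps$, the theorem follows from Propositions~\ref{prop:limit} and~\ref{prop:positive}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:invariants}]
For the first statement, apply Theorem~\ref{thm:lln} to $\phi=\sum_Km_K\crn(K)$ and use~\eqref{eq:lackenby}. The number of prime summands, the genus, the bridge number minus one and the logarithm of the determinant are additive~\cite{BZ}. So are the braid index minus one~\cite{BM} and the simplicial volume~\cite{Som}. Each is nonnegative, is bounded by a constant multiple of the crossing number, and is positive on the figure-eight knot. Theorem~\ref{thm:lln} therefore gives a finite positive limit in each case.
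\end{proof}

\section{Future Directions}

If crossing number is additive under connected sum, as is conjectured, then Theorem~\ref{thm:lln} gives $\crn(\gamma_n)/n\to\Lambda$. We have not proved that this limit exists unconditionally.

Our exponent $\eps$ is not explicit, and it is surely far from optimal. The two halves of a polygon come into contact about $\sqrt n$ times, which suggests that the largest prime summand grows like a power of $n$. It would be interesting to prove this and to find the power. The same contacts may make the variance of $m_K$ have order $n\log n$, as happens for the range of a three-dimensional walk. That would distinguish these polygons from the self-avoiding ones of~\cite{CDSSU}, where the counts look Poisson.

The main remaining problem is localization under conditioning. The exceptional events in this paper have polynomially small probability, while a fixed knot type is much rarer than that. To reach the knot entropy conjecture by this route, one would have to find beads in a polygon conditioned on its knot type.

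\begin{thebibliography}{99}

\bibitem{BB} R. F. Bass and K. Burdzy, \emph{Cutting Brownian paths}, Mem. Amer. Math. Soc. 137 (1999), no.~657.

\bibitem{BM} J. S. Birman and W. W. Menasco, Studying links via closed braids IV: composite links and split links, \emph{Invent. Math.} 102 (1990), 115--139.

\bibitem{BZ} G. Burde and H. Zieschang, \emph{Knots}, 2nd ed., de Gruyter, Berlin, 2003.

\bibitem{Bur} K. Burdzy, Cut points on Brownian paths, \emph{Ann. Probab.} 17 (1989), 1012--1036.

\bibitem{CDSSU} J. Cantarella, T. Deguchi, H. Schumacher, C. Shonkwiler and E. Uehara, Random knotting in very long off-lattice self-avoiding polygons, arXiv:2601.04102.

\bibitem{CDS} J. Cantarella, T. Deguchi and C. Shonkwiler, Probability theory of random polygons from the quaternionic viewpoint, \emph{Comm. Pure Appl. Math.} 67 (2014), 1658--1699.

\bibitem{CGKS} J. Cantarella, A. Y. Grosberg, R. Kusner and C. Shonkwiler, The expected total curvature of random polygons, \emph{Amer. J. Math.} 137 (2015), 411--438. arXiv:1210.6537.

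\bibitem{Diao} Y. Diao, The knotting of equilateral polygons in $\R^3$, \emph{J. Knot Theory Ramifications} 4 (1995), 189--196.

\bibitem{DDKMS} Y. Diao, A. Dobay, R. B. Kusner, K. Millett and A. Stasiak, The average crossing number of equilateral random polygons, \emph{J. Phys. A} 36 (2003), 11561--11574.

\bibitem{DE} Y. Diao and C. Ernst, The average crossing number of Gaussian random walks and polygons, in \emph{Physical and Numerical Models in Knot Theory}, World Scientific, 2005, 275--292.

\bibitem{DNS} Y. Diao, J. C. Nardo and Y. Sun, Global knotting in equilateral random polygons, \emph{J. Knot Theory Ramifications} 10 (2001), 597--607.

\bibitem{DPS} Y. Diao, N. Pippenger and D. W. Sumners, On random knots, \emph{J. Knot Theory Ramifications} 3 (1994), 419--429.

\bibitem{DIM} R. T. Durrett, D. L. Iglehart and D. R. Miller, Weak convergence to Brownian meander and Brownian excursion, \emph{Ann. Probab.} 5 (1977), 117--129.

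\bibitem{Jun} D. Jungreis, Gaussian random polygons are globally knotted, \emph{J. Knot Theory Ramifications} 3 (1994), 455--464.

\bibitem{Kat} V. Katritch, W. K. Olson, A. Vologodskii, J. Dubochet and A. Stasiak, Tightness of random knotting, \emph{Phys. Rev. E} 61 (2000), 5545--5549.

\bibitem{Lac} M. Lackenby, The crossing number of composite knots, \emph{J. Topol.} 2 (2009), 747--768.

\bibitem{Law} G. F. Lawler, Cut times for simple random walk, \emph{Electron. J. Probab.} 1 (1996), paper 13.

\bibitem{Pip} N. Pippenger, Knots in random walks, \emph{Discrete Appl. Math.} 25 (1989), 273--278.

\bibitem{Som} T. Soma, The Gromov invariant of links, \emph{Invent. Math.} 64 (1981), 445--454.

\bibitem{SSW} C. E. Soteros, D. W. Sumners and S. G. Whittington, Entanglement complexity of graphs in $\mathbb Z^3$, \emph{Math. Proc. Cambridge Philos. Soc.} 111 (1992), 75--91.

\bibitem{Spi} F. Spitzer, Some theorems concerning 2-dimensional Brownian motion, \emph{Trans. Amer. Math. Soc.} 87 (1958), 187--197.

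\bibitem{SW} D. W. Sumners and S. G. Whittington, Knots in self-avoiding walks, \emph{J. Phys. A} 21 (1988), 1689--1694.

\bibitem{Tub} L. Tubiana, On the factorization of composite polymer knots into separated prime components, arXiv:1402.2819.

\bibitem{Wel} D. J. A. Welsh, On the number of knots and links, in \emph{Sets, Graphs and Numbers}, Colloq. Math. Soc. J\'anos Bolyai 60, North-Holland, 1992, 713--718.

\bibitem{XTDW} A. Xiong, A. J. Taylor, M. R. Dennis and S. G. Whittington, Knot probabilities in equilateral random polygons, \emph{J. Phys. A} 54 (2021), 405001.

\end{thebibliography}

\end{document}
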